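\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\pr}{\mathbb P}
\newcommand{\oo}{\mathcal O}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\age}{\operatorname{age}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\pf}[1]{\langle #1\rangle}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{rem}[teo]{Remark}

\begin{document}

\title{Higher Selmer spaces via slope inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The moments of Selmer groups of elliptic curves are indexed by finite abelian groups $H$. Over a function field, the $H$-moment counts points on the moduli space of elliptic surfaces with an embedding of $H$ in the Selmer group. We prove that every component of this space is of general type when $H$ has order at least $7$ and the height exceeds an absolute constant. In particular, triples of $2$-Selmer classes and pairs of $3$-Selmer classes admit no rational parametrisation. As an application, we bound by $6$ the number of Tate--Shafarevich classes in a rational family through a very general elliptic surface.
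\end{abstract}

\section*{Introduction}

In \cite{BS}, Bhargava and Shankar computed the average size of the $n$-Selmer group of elliptic curves for $n=2,3,4,5$. Their starting point is a description of Selmer classes by the points of a vector space: binary quartics, ternary cubics, and so on. The same description works over function fields \cite{dJ}, \cite{BSW}. Bhargava, Shankar and Swaminathan \cite{BSS} used a similar one for pairs of $2$-Selmer classes.

The distribution of Selmer groups conjectured by Poonen and Rains \cite{PR} is governed by all the moments, that is, by the average number of embeddings of a given finite abelian group $H$. The non-trivial groups reached by the works above are exactly those of order at most $5$. It is a natural problem whether larger groups can be treated in the same way (see \cite{BH} for a large catalogue of parametrisations). The usual explanation for stopping at $n=5$ is that the modular curve $X(n)$ is irrational for $n\geq 6$. This concerns only one kind of parametrisation, and it says nothing about $(\Z/2)^3$ or $(\Z/3)^2$.

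The problem has a precise geometric form. Let $S_{d,H}$ be the moduli space of elliptic surfaces of height $d$ over $\pr^1$ with an embedding of $H$ in the Selmer group. Selmer spaces were introduced by Landesman \cite{La}, and their monodromy is studied there and in \cite{FLR}. A parametrisation by freely chosen polynomials would make the components of $S_{d,H}$ unirational.

We show that this is impossible as soon as $|H|\geq 7$. There is a constant $d_0$, \emph{independent of $H$}, such that all the components of $S_{d,H}$ are of general type for $d\geq d_0$ (Theorem \ref{main}). We make no attempt to optimise $d_0$, and we do not decide the remaining case $H=\Z/6$ (Remark \ref{small}).

The closest results we know of in the literature concern other moduli spaces. Fortuna and Mezzedimi \cite{FoM} treat elliptic K3 surfaces with an additional divisor class by means of modular forms, which are not available for $d>2$. Farkas and Mullane \cite{FaM} treat Hurwitz spaces. Like them, we follow the strategy of Harris and Mumford \cite{HM}: find a good effective divisor, and control the singularities.

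The effective divisor comes from the principle, used by Cornalba and Harris \cite{CH} and in another form by Moriwaki \cite{Mo}, that semistability on the general fibre of a family forces positivity on the base. A Selmer class of order $n$ determines a $\pr^{n-1}$-bundle on $\pr^1$. An argument of Grauert--M\"ulich type shows that this bundle is almost semistable. We deduce a slope inequality, analogous to the one given by the Maroni divisor for trigonal curves \cite{St}. We then add these inequalities over \emph{all} the elements of $H$, with suitable weights. The sum involves a constant greater than $60(1-1/|H|)$, while the canonical class requires a constant greater than $52$.

Section \ref{one} contains the slope inequality (Theorem \ref{slope}) and its weighted form (Corollary \ref{sum}). In section \ref{two} we state the main theorem and estimate the canonical class. In section \ref{three} we deal with the singularities, conclude the proof, and give the application to Tate--Shafarevich groups (Corollary \ref{sha}). We work over $\C$.

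\section{A slope inequality for Selmer classes}\label{one}

Throughout the paper $d\geq 600$. Let $U$ be the set of pairs $(A,B)$ of binary forms of degrees $4d$ and $6d$ such that $\Delta=4A^3+27B^2$ has simple roots. A pair defines the elliptic curve $E\colon y^2=x^3+Ax+B$ over $\C(z)$, with $j=1728\cdot 4A^3/\Delta$. Call $\mathcal E\to\pr^1$ the smooth part of its Weierstrass fibration, and set
$$\Sel(E)=\varinjlim H^1(\pr^1,\mathcal E[n]).$$
A class in $H^1(\pr^1,\mathcal E[n])$ is an $E[n]$-torsor on the complement of the roots of $\Delta$ such that the loop around each root has a fixed point. This loop acts as an affine transvection. Its fixed set is a coset of the subgroup $\mu_n\subset E[n]$ spanned by the vanishing cycle.

\begin{rem}\label{mono}
Two roots of $\Delta$ can collide in two generic ways. In both cases we enclose them in a small disc, and call $g_1,g_2$ their monodromies on the torsor.

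(1) \emph{The limit fibre is cuspidal.} The two loops generate the braid group $B_3=\pi_1(\A^2\setminus\{4a^3+27b^2=0\})$, and the vanishing cycles form a basis of the first homology. The two fixed cosets therefore meet in one point, and the torsor has a unique section on the disc. This is also the only fixed point of $g_1g_2$. So a class is determined by its restriction outside the disc, and the collision has trivial monodromy on $\Sel(E)$.

As $U$ is connected, it follows that the loops around the roots generate $B_3$, and hence $SL_2(\Z)$, for every pair. Thus $E$ has no torsion sections, and $H^1(\pr^1,\mathcal E[n])$ is the $n$-torsion of $\Sel(E)$.

(2) \emph{The limit fibre is of type $I_2$.} The vanishing cycles agree. The difference of the two fixed cosets lies in $E[n]/\mu_n=\frac1n\Z/\Z$, and defines up to sign a character $\chi\colon\Sel(E)\to\Q/\Z$. The monodromy $r$ of the collision exchanges the commuting transformations $g_1,g_2$ and changes nothing else. Hence $r^2=1$, and $v-rv$ is trivial outside the disc. The loops outside the disc generate $SL_2(\Z)$, because we can create a cusp there, so no non-zero translation commutes with all of them. Therefore $rv=v$ if and only if $\chi(v)=0$.
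\end{rem}

\begin{defi}
Let $H$ be a finite abelian group. The pairs formed by a point of $U$ and an injection $H\hookrightarrow\Sel(E)$ make up a finite \'etale cover of $U$. The \emph{Selmer space} $S_{d,H}$ is its quotient by $\C^*\times SL_2$, which acts by rescaling the equation and changing the coordinate $z$.
\end{defi}

This space has dimension $10d-2$. Note that $-1\in\C^*$ identifies each injection with its opposite.

The group $\mathcal E[n]$ acts by translations on the projective bundle over $\pr^1$ with fibres $\pr H^0(E_z,\oo(nO))$. We can twist this bundle by a class $v$ of order $n$. The result has the form
$$P_v=\pr\bigl(\oo(a_1)\oplus\dots\oplus\oo(a_n)\bigr),\qquad a_1\geq\dots\geq a_n .$$
The next proof adapts that of the Grauert--M\"ulich theorem \cite{OSS}.

\begin{prop}\label{GM}
For a general point of $U$ and any class $v$ of order $n\geq2$, we have $a_r-a_{r+1}\leq 1$ for all $r$.
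\end{prop}

\begin{proof}
Let $\widetilde U\to U$ be a connected component of the cover parametrising $v$, and consider
$$\mathrm{ev}\colon\widetilde U\times\A^1\longrightarrow\A^1\times\A^2,\qquad (A,B,v,z)\mapsto(z,A(z),B(z)).$$
Along a component of a general fibre the elliptic curve is constant, and the monodromy of the torsor is a subgroup $\Gamma\subseteq E[n]$. We claim that $\Gamma=E[n]$.

Remove the locus $\Delta(z)=0$. The evaluation map on $U\times\A^1$ is then smooth, with non-empty connected fibres. By \cite[Lemma 1.5]{No}, the fundamental groups of the general fibre, of the source and of the target of such a map form a right exact sequence. It follows that $\Gamma$ is normalised by the whole monodromy group, so $\Gamma=mE[n]$ for some $m\mid n$. It also follows that the monodromy on the torsor modulo $\Gamma$ factors through $B_3$. Each standard generator of $B_3$ is conjugate to the loop around a root, so it has fixed points. The two fixed sets are cosets of the two axes of $(\Z/m)^2$, and hence they meet. This means that $(n/m)v=0$, that is, $m=1$.

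Locally $P_v$ is a pull-back by $\mathrm{ev}$. So are its transition functions, as they are sections of an \'etale group scheme. Hence $P_v$ has a flat connection along the fibres of $\mathrm{ev}$, regular also at the roots of $\Delta$. The same holds in the chart at infinity. On a line $\{u\}\times\pr^1$, the tangent spaces to these fibres form the bundle of variations of $(A,B)$ vanishing at $z$, which is $\oo(-1)^{10d}$.

Suppose that $a_r-a_{r+1}\geq2$ on a dense open set, and consider there the Harder--Narasimhan subbundle $\bigoplus_{i\leq r}\oo(a_i)$. Its second fundamental form is a map
$$\oo(-1)^{10d}\longrightarrow\bigoplus_{i\leq r<i'}\oo(a_{i'}-a_i),$$
and so it vanishes. The subbundle is thus parallel, and its fibre is $\Gamma$-invariant. But $E[n]$ preserves no proper linear subspace of $\pr H^0(\oo(nO))$.
\end{proof}

\subsection{Degenerations}

Let $M$ be the GIT quotient by $SL_2$ of the weighted projective space of all pairs $(A,B)$. Let $M^\circ$ be the open set where $AB\Delta$ has simple roots and no non-trivial automorphism of $\pr^1$ preserves $j$. Its complement contains four divisors:
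\begin{itemize}
\item $\mathcal A$ and $\mathcal B$, where $A$, respectively $B$, has a double root;
\item $\mathcal R$, where $A$ and $B$ have a common root (a cuspidal fibre);
\item $\mathcal N$, where there is a fibre of type $I_2$.
\end{itemize}
Fix a component $S$ of $S_{d,H}$. Let $X$ be a projective resolution of the normalisation of $M$ in $\C(S)$. We choose it to be an isomorphism over $M^\circ$, and such that the preimage $\partial$ of $M\setminus M^\circ$ is a divisor. A component $D$ of $\partial$ is \emph{principal} if it dominates one of the four divisors, and \emph{exceptional} otherwise. An inequality in $\mathrm{Pic}(X)_\Q$ means that the difference is effective. To prove one, we may discard closed subsets of codimension two of $X$, and we do so freely.

Ordering the $22d$ roots of $AB\Delta$ gives a Galois cover $T\to X$, \'etale outside $\partial$, and a family $\pi\colon Y\to T$ of stable pointed rational curves. Set $\omega=\omega_\pi$. For $c=0,1728,\infty$, call $\Sigma_c$ the sum of the sections given by the roots of $A,B,\Delta$, and set $\epsilon_c=3,2,1$ respectively.

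The function $j$ extends to a morphism $Y\to\pr^1$. Indeed, the fibres over $0$, $1728$ and $\infty$ would all pass through a point of indeterminacy, whereas at most two among the sections and the components of a special fibre pass through any point. Write
$$j^*(c)=\epsilon_c\Sigma_c+J_c,\qquad \lambda=\tfrac1{12}j^*\oo(1),$$
with $J_c$ vertical and effective. The class $\lambda$ has degree $d$ on the fibres, and $\lambda^2=\lambda\Sigma_c=\lambda J_c=0$.

For $D\subset\partial$, let $Y_D$ be the fibre over a general point above $D$. Let $t$ be a local equation of the boundary of $T$ at that point, and $N$ the ramification index. To a node $e$ of $Y_D$ we attach the following numbers.
\begin{itemize}
\item If $Y$ has local equation $uu'=t^a$ at $e$, then $\ell_e=a/N$. These lengths make the dual graph a metric tree. A vertical divisor corresponds to a piecewise linear function on it, whose values at the vertices are the multiplicities divided by $N$. Call $\phi_c$ the function of $J_c$.
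\item The node divides $Y_D$ into two \emph{sides}, and $k_e\leq d/2$ is the smaller of their $\lambda$-degrees.
\item If $j(e)=c\in\{0,1728,\infty\}$, then $\epsilon_e=\epsilon_c$ and $m_e$ is the absolute value of the slope of $\phi_c$ on $e$, an integer. Otherwise $\epsilon_e=1$ and $m_e=0$.
\end{itemize}
If $j(e)\neq c$, then $J_c$ has degree $0$ on each side of $e$. Therefore
\begin{equation}\label{count}
\mbox{if $j(e)\neq c$, a side of degree $k$ contains $12k/\epsilon_c$ points of $\Sigma_c$.}
\end{equation}
So $k_e\in\frac16\Z$ if $j(e)=0$, $k_e\in\frac14\Z$ if $j(e)=1728$, and $k_e\in\frac12\Z$ otherwise. A side of degree $0$ contains $m_e/\epsilon_e\geq2$ marked points, and $\phi_{j(e)}$ increases towards it.

For a function $F$ of the nodes, set $[F]=\sum_D\bigl(\sum_e\ell_eF(e)\bigr)D$. In particular, let
$$I_c=[m^2\,\mathbf 1_{j=c}],\qquad \delta=[\mathbf 1_{k=1/6}].$$
For a class $\xi$ of codimension two on $Y$, let $\pf\xi$ be its push-forward to $X$ divided by $\deg(T/X)$. For a class on a generically finite cover of $Y$, we also divide by the degree of that cover. If $J$ is vertical, then $\pf{J^2}=-[\mathrm{slope}^2]$. Hence
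\begin{equation}\label{psi}
\pf{\omega\Sigma_c}=-\pf{\Sigma_c^2}=-\pf{J_c^2}/\epsilon_c^2=I_c/\epsilon_c^2 .
\end{equation}

\begin{rem}\label{tails}
(1) Take a minimal side of degree $1/6$, and let $Z$ be its component through the attaching node. This node maps to $0$. No side has degree $1/12$, so $j$ has degree $2$ on $Z$. At any other point of $Z$ over $0$ or $1728$, the local degree is a multiple of $3$ or $2$ respectively. Thus $j|_Z$ is the double cover branched at $0$ and $1728$, which is the $j$-map of $y^2=x^3+x+z$. In a nearby fibre, any side of degree $1/6$ therefore corresponds to a disc with two roots of $\Delta$ whose vanishing cycles form a basis. Every Selmer class has a unique section on this disc.

(2) If $D$ dominates $\mathcal N$, then $Y_D=Z_0\cup Z_1$, where $Z_1$ carries just the two colliding roots. Call $\ell_D$ the length of the node, and $\chi_D$ the restriction of $\chi$ to $H$. We have $\ell_D=1/2$ if $r=\pm1$ on $H$, and $\ell_D=1$ otherwise.
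\end{rem}

\subsection{The theorem}

Let $\alpha$ be the $n$-periodic function with $\alpha(i)=i(n-i)/2n$ for $0\leq i\leq n$, and let $\bar\alpha$ be its mean. Set $\alpha_s=(\alpha(i-s)-\bar\alpha)_{i\in\Z/n}\in\Q^n$. Let $(w_1,\dots,w_n)=(0,2,3,\dots,n)$, with mean $\bar w$. Elementary summation gives, for $0\leq s\leq n$,
\begin{gather*}
p_n(s):=\tfrac12|\alpha_s-\alpha_0|^2=\frac{s(n-s)\bigl(s(n-s)+2\bigr)}{24n},\\
h_n:=\tfrac12|\alpha_0|^2=\frac{(n^2-1)(n^2+11)}{1440\,n},\qquad
c_n:=\sum_i(w_i-\bar w)^2=\frac{(n^2-1)(n^2+12)}{12\,n}.
\end{gather*}
The mean of $p_n$ on $\Z/n$ is $2h_n$.

\begin{teo}\label{slope}
Let $v\in H$ have order $n\geq2$. Then
$$h_nI_\infty\ \geq\ \frac{c_n}{72}\Bigl(1-\frac2d\Bigr)\delta+\sum_{D\to\mathcal N}\ell_D\,b_v(D)\,D,$$
where $b_v(D)=4h_n-p_n(n\chi_D(v))$. For any $D$ such that $v$ is trivial outside the disc of the two colliding roots, one may take instead $b_v(D)=c_n(d-\frac32)-12h_n$.
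\end{teo}

\begin{proof}
Call \emph{special} the divisors $D$ for which the second value is chosen. We extend $P_v$ to the degenerate fibres, and then bound its second Chern character.

\medskip\noindent\emph{(1) Theta frames.}
We pass to a smooth variety $\widetilde Y$, proper and generically finite over $Y$, on which $E$ extends to a family of smooth or nodal Weierstrass cubics with Hodge bundle $\lambda$. We may assume that $E[n]$ and the torsor $v$ are generically trivial on $\widetilde Y$, and that all the $\Q$-divisors used below are integral. Let $V_0$ be the direct image of $\oo(nO)$, twisted by $\bar w\lambda$. The order of pole gives a flag $G_1\subset\dots\subset G_n=V_0$ with quotients of class $(\bar w-w_i)\lambda$. In particular $\det V_0$ is trivial.

Where $j\neq\infty$, there are finitely many frames of $V_0$ of determinant $1$ in which $E[n]$ acts through the standard Heisenberg matrices. We may assume that one of them is defined on $\widetilde Y$. Then $V_0=\oo^n$ on $\{j\neq\infty\}$, and translations act by constant matrices.

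Near a point with $j=\infty$ the curve is $\C^*/q^\Z$, where $q$ is an equation of $j^*(\infty)$. Consider the functions
$$\vartheta_i=\sum_{l\equiv i\ (n)}q^{l(l-n)/2n}(-u)^l .$$
Up to a common factor they form a constant frame. The subgroup $\mu_n$ acts on them diagonally, and $q^{1/n}$ permutes them cyclically. The functions $q^{\alpha(i)}\vartheta_i$ remain a basis of $H^0(\oo(nO))$ at $q=0$. Hence the translate of $V_0$ by a point of $q^{s/n}\mu_n$ is
\begin{equation}\label{tate}
\textstyle\bigoplus_i q^{\alpha_s(i)}\oo\,\vartheta_i .
\end{equation}

\noindent\emph{(2) A first extension.}
We use the generic section of the torsor to identify its points with translations. Along each section $\sigma\subset\Sigma_\infty$, the points fixed by the local monodromy form a coset $q^{s_\sigma/n}\mu_n$, and $s_\sigma$ is locally constant on the preimage of $\sigma$.

For $D$ over $\mathcal N$, let $C_D$ be the vertical divisor with values $0$ on $Z_0$ and $\ell_D$ on $Z_1$. Let $s_1,s_2$ belong to the two sections meeting $Z_1$. If $D$ is not special, set $\beta_D=\alpha_{s_1}+\alpha_{s_2}$. If $D$ is special, the torsor has a section $\tau$ near $Z_0$, and we set $\beta_D=2\alpha_{s_0}$, where $s_0$ is the coset of $\tau$ at the node. Define
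$$V'=\bigoplus_i\oo\Bigl(-\sum_\sigma\alpha_{s_\sigma}(i)\,\sigma-\sum_D\beta_D(i)\,C_D\Bigr)\vartheta_i$$
near the preimages of $\Sigma_\infty$ and of the $C_D$, and $V'=\oo^n$ elsewhere. By (\ref{tate}), $\pr(V')$ is the pull-back of $P_v$ over the generic point of $T$.

The lines $\C\vartheta_i$ are constant along each connected component of these preimages. So we may compute $\ch_2(V')$ one component at a time, as for a sum of line bundles. We have $\pf{C_D^2}=-\ell_DD$, and each of the two sections contributes $\ell_DD$ to $\pf{C_D\Sigma_\infty}$. With (\ref{psi}) we get
\begin{equation}\label{first}
\pf{\ch_2V'}=-h_nI_\infty+\sum_D\ell_D\Bigl(\beta_D\cdot(\alpha_{s_1}+\alpha_{s_2})-\tfrac12|\beta_D|^2\Bigr)D .
\end{equation}
The bracket equals $4h_n-p_n(s_1-s_2)$ if $D$ is not special, and it is at least $-12h_n$ if $D$ is special.

\medskip\noindent\emph{(3) A better extension.}
Define an effective vertical divisor $\Xi$ as follows. Over a special $D$, it has values $\ell_D$ on $Z_0$ and $0$ on $Z_1$. Elsewhere, its value on a component $Z$ is $\frac16\sum\ell_e$, summed over the sides of degree $1/6$ containing $Z$. Then
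\begin{equation}\label{xi}
\pf{\lambda\Xi}=\frac{\delta}{36}+d\sum_{\rm special}\ell_DD,\qquad
\pf{\Xi^2}=-\frac{\delta}{36}-\sum_{\rm special}\ell_DD .
\end{equation}
By Remark \ref{tails}, the torsor has a section $\tau$ near each connected component of the support of $\Xi$. There $V'=\tau V_0$, by (\ref{tate}). We replace it by
$$V=\sum_i\tau G_i\bigl((\bar w-w_i)\Xi\bigr),$$
and set $V=V'$ elsewhere. The sheaf $V$ is locally free with trivial determinant. The effect on the quotients of the flag is to change $\lambda$ into $\lambda+\Xi$, so
\begin{equation}\label{second}
\ch_2V=\ch_2V'+c_n\bigl(\lambda\Xi+\tfrac12\Xi^2\bigr).
\end{equation}

\noindent\emph{(4) The estimate.}
We argue as in the usual proof of Bogomolov's inequality for unstable sheaves. Shift the $a_i$ by a rational number so that $\sum a_i=0$. Enlarging $T$ if necessary, the splitting of $P_v$ on the generic fibre gives a flag of saturated subsheaves $F_1\subset\dots\subset F_n=V$. Set $\xi_i=c_1(F_i/F_{i-1})$. The quotients are torsion free of rank one, so $\frac12\sum\xi_i^2-\ch_2V$ is effective.

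The class $\xi_i-\frac{a_i}d\lambda$ is represented by a vertical $\Q$-divisor. By Zariski's lemma, its square has non-positive push-forward. As $\lambda^2=0$, we find
$$\pf{\ch_2V}\leq\frac1d\sum_ia_i\pf{\xi_i\lambda}=\frac1d\sum_{r<n}(a_r-a_{r+1})\pf{c_1(F_r)\lambda}.$$
Let $N_r=\sum_{i\leq r}(\bar w-w_i)\geq0$. On $\{j\neq\infty\}$, the sheaf $\bigwedge^rV$ is contained in a sum of copies of $\oo(N_r\Xi)$. Restricting to a general fibre of $j$, we obtain $\pf{c_1(F_r)\lambda}\leq N_r\pf{\lambda\Xi}$. Moreover $\sum N_r\leq\sum N_r(w_{r+1}-w_r)=c_n$. Proposition \ref{GM} now gives
$$\pf{\ch_2V}\leq\frac{c_n}d\pf{\lambda\Xi}.$$
Together with (\ref{first}), (\ref{xi}) and (\ref{second}), this is the statement.
\end{proof}

Let us say that $H$ is \emph{minimal} if its order is a prime $\geq7$ or one of $8,9,10,12,15,25$. Every abelian group of order at least $7$ has a minimal subgroup. Write $n(v)$ for the order of $v$.

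\begin{lem}\label{weights}
If $H$ is minimal, there are rational numbers $x_v>0$, for $v\in H\setminus\{0\}$, such that $\sum x_v\,p_{n(v)}(n(v)\chi(v))=1$ for every non-zero character $\chi\colon H\to\Q/\Z$. They satisfy $\sum x_vc_{n(v)}>52.2$.
\end{lem}

\begin{proof}
It suffices to make the sum independent of $\chi\neq0$, and then to rescale. If $H$ is elementary abelian, equal weights will do. Otherwise, give the weight $24n\,y_C/\varphi(n)$ to each generator of a cyclic subgroup $C$ of order $n$. If $\chi|_C$ has order $m$, then $C$ contributes $y_C\,r_n(m)$, where $r_n(m)$ is the mean of $24n\,p_n$ on the elements of order $m$. We have $r_n(1)=0$, $r_2(2)=3$, $r_3(3)=8$, $r_5(5)=36$, and
$$\begin{array}{c|l|l}
n&m&r_n(m)\\ \hline
4&4,2&15,\ 24\\
6&6,3,2&35,\ 80,\ 99\\
8&8,4,2&159,\ 168,\ 288\\
9&9,3&248,\ 360\\
10&10,5,2&291,\ 456,\ 675\\
12&12,6,4,3,2&719,\ 440,\ 783,\ 1088,\ 1368\\
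15&15,5,3&1556,\ 2196,\ 2600\\
25&25,5&13236,\ 16500
\end{array}$$
The following choices give the same total for all $\chi\neq0$:
$$\begin{array}{c|l|l|c}
H&|C|&y_C&\mbox{total}\\ \hline
\Z/8&8,4,2&1,\ 5,\ 18&288\\
\Z/9&9,3&1,\ 14&360\\
\Z/10&10,5,2&3,\ 32,\ 165&2520\\
\Z/12&12,6,4,3,2&1,\ 6,\ 27,\ 56,\ 78&2016\\
\Z/15&15,5,3&1,\ 29,\ 80&3240\\
\Z/25&25,5&3,\ 272&49500\\
\Z/6\times\Z/2&6,3,2&1,\ 6,\ 15&288\\
\Z/4\times\Z/2&4,\ 2\ (C=2H),\ 2\ (C\neq2H)&1,\ 2,\ 4&48
\end{array}$$
Averaging over all characters, we get $\sum x_vh_{n(v)}=\frac12(1-1/|H|)$. Now $c_n/h_n=120(n^2+12)/(n^2+11)$. Hence $\sum x_vc_{n(v)}$ exceeds $52.5$ if $|H|\geq8$, and it equals $366/7>52.2$ if $|H|=7$.
\end{proof}

\begin{cor}\label{sum}
Let $H$ be minimal, and let $d$ exceed a suitable absolute constant. Set $\eta=0.725\,(1-2/d)$. There is a positive $h<0.435$ such that
$$hI_\infty\geq\eta\,\delta+\sum_{D\to\mathcal N}(4h\ell_D-2\ell_D+1)D.$$
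\end{cor}

\begin{proof}
Scale the $x_v$ down so that $\sum x_vc_{n(v)}=52.2$. Set $h=\sum x_vh_{n(v)}<52.2/120$, and add the inequalities of Theorem \ref{slope} with these weights. The sum $\sum x_vb_v(D)$ is at least $4h-1$, and it equals $4h$ if $\chi_D=0$. This is enough unless $\ell_D=1/2$ and $\chi_D\neq0$.

In that case, by Remarks \ref{mono} and \ref{tails}, $r=-1$ on $H$ and $2H\neq0$. Every element $2v=v-rv$ of $2H$ is trivial outside the disc. Using the second value of $b$ for these elements, we get
$$\sum_v x_vb_v(D)\geq4h-1+\sum_{0\neq u\in2H}x_u\bigl(c_{n(u)}(d-\tfrac32)-16h_{n(u)}\bigr).$$
If $|H|$ is prime, the last sum exceeds $52.2\,(d-2)$. For each of the finitely many other minimal groups, it exceeds $1$ when $d$ is large.
\end{proof}

\section{Bounds on the canonical class}\label{two}

Our main result is the following.

\begin{teo}\label{main}
There is a constant $d_0$ such that, for every $d\geq d_0$ and every finite abelian group $H$ of order at least $7$, all the irreducible components of $S_{d,H}$ are of general type.
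\end{teo}

If $H'\subset H$, each component of $S_{d,H}$ is generically finite over a component of $S_{d,H'}$. So we assume from now on that $H$ is minimal.

We first compare $K_X$ with the boundary classes. Set $\Sigma=\Sigma_0+\Sigma_{1728}+\Sigma_\infty$, and consider on $Y$ the line bundles
$$L_1=\omega^2(\Sigma),\qquad L_2=\omega\otimes j^*\Omega_{\pr^1}(\log\{0,1728,\infty\})=\omega(12\lambda).$$
By duality, they have no $H^1$ on the fibres. The logarithmic differential $dj$ gives a map $\pi_*L_2\to\pi_*L_1$, and this map is injective on every fibre. Indeed, a section in the kernel is supported on a subcurve contracted by $j$. It is therefore a section of the dualising sheaf of a union of rational trees, and so it is zero. The cokernel $\mathcal Q$ is thus locally free, of rank $(22d-3)-(12d-1)=10d-2$.

For $D\subset\partial$, let $\gamma$ be the generator of the inertia group which multiplies $t$ by $\exp(2\pi i/N)$. It acts on the fibre $\mathcal Q_D$ with eigenvalues $\exp(2\pi i\theta)$, where $0\leq\theta<1$. Call $\age(D)$ the sum of the numbers $\theta$. Finally, set
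$$\mu_c(D)=\int_0^\infty\#\pi_0\{\phi_c>y\}\,dy .$$

\begin{prop}\label{canon}
We have
$$K_X+\partial\geq\Bigl[5k\Bigl(1-\frac kd\Bigr)-1+\frac{m^2}{2\epsilon^2}-\frac m{2\epsilon}\Bigr]+\sum_D\Bigl(\age(D)+\sum_c\frac{\mu_c(D)}{\epsilon_c}\Bigr)D .$$
\end{prop}

\begin{proof}
The bundle $\pi_*L_1$ is the pull-back of the logarithmic cotangent bundle of $\overline M_{0,22d}$. So it maps to $\Omega_T(\log)$, which is the pull-back of $\Omega_X(\log\partial)$. This map is generically onto, since the marked points determine $j$. It kills $\pi_*L_2$, since $j$ deforms along with the pointed curve. We obtain an equivariant generic isomorphism $\mathcal Q\to\Omega_T(\log)$.

The target has a $\gamma$-invariant local basis. Hence the image of a local eigensection with eigenvalue $\exp(2\pi i\theta)$ is divisible by $t^{N\theta}$. Taking determinants,
$$K_X+\partial\geq c_1(\mathcal Q)+\sum_D\age(D)D,$$
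where $c_1(\mathcal Q)$ is pushed forward to $X$ and divided by the degree. Since $\pf{\omega^2}=-[1]$, Riemann--Roch and (\ref{psi}) give
$$c_1(\mathcal Q)=-[1]+\sum_cI_c/\epsilon_c^2-6\pf{\lambda\omega}.$$

Up to a pull-back, the class $2\lambda+d\omega$ is vertical, with slopes $\pm(2k-d)$. Squaring it, we find $\pf{\lambda\omega}=[k(1-k/d)]$.

The degree of $\omega$ on a connected subcurve meeting the rest of the fibre in $b$ points is $b-2$. Integrating over the sets $\{\phi_c>y\}$, we get $\pf{\omega J_c}=[m\mathbf 1_{j=c}]-2\sum\mu_c(D)D$. Therefore
$$12\pf{\lambda\omega}-I_c/\epsilon_c-[m\mathbf 1_{j=c}]+2\sum_D\mu_c(D)D=0 .$$
Add these three relations to $c_1(\mathcal Q)$ with coefficients $1/(2\epsilon_c)$. As $\sum_c6/\epsilon_c=11$, the statement follows.
\end{proof}

We now bring in the slope inequality. Define
$$F=5k\Bigl(1-\frac kd\Bigr)-1+\frac{m^2}{2\epsilon^2}-\frac m{2\epsilon}-hm^2\,\mathbf 1_{j=\infty}+\eta\,\mathbf 1_{k=1/6}+\frac m\epsilon\,\mathbf 1_{k=0},$$
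$$\mu(D)=\sum_c\frac{\mu_c(D)}{\epsilon_c}-\sum_{k_e=0}\frac{\ell_em_e}{\epsilon_e}.$$
Each interior point of an edge with $k=0$, at level $y$, bounds its own component of $\{\phi_c>y\}$. Hence $\mu(D)\geq0$. Proposition \ref{canon} and Corollary \ref{sum} give
\begin{equation}\label{key}
K_X\geq\sum_D(\Phi(D)-1)D,
\end{equation}
where $\Phi(D)=1$ if $D$ dominates $\mathcal N$, and otherwise
$$\Phi(D)=\sum_e\ell_eF(e)+\mu(D)+\age(D).$$

\begin{lem}\label{F}
(1) There is an absolute constant $\rho>0$ such that $F\geq\rho(1+m^2)$ at every node. If $k\geq1$, then $F>3$.

(2) We have $\Phi(D)\geq1$ for every principal $D$, and $\Phi(D)>1$ if $D$ dominates $\mathcal R$.
\end{lem}

\begin{proof}
(1) If $k=0$, then $s=m/\epsilon\geq2$ and $F\geq-1+0.065s^2+s/2\geq0.26$. Suppose that $k>0$. For $j(e)=0,1728,\infty$, the terms involving $m$ are at least $-1/9$, $-1/8$, $-0.96$ respectively. Recall that $d\geq600$, and use the values of $k$ allowed by (\ref{count}). We get $F>0.4$ if $j(e)=0$, $F>0.1$ if $j(e)=1728$, and $F>0.5$ otherwise. As $F\geq m^2/18-m/2-1$ in all cases, the first claim follows. If $k\geq1$, then $F\geq4-5/d-0.96>3$.

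(2) By Remark \ref{mono}, $X$ is unramified over $\mathcal A$, $\mathcal B$ and $\mathcal R$. Over $\mathcal A$ or $\mathcal B$ there is a single node, with $\ell=1/2$ and $F=2$.

Near $\mathcal R$ the local model is $A=z+s$, $B=z$, and the two roots of $\Delta$ have size $|s|^{3/2}$. There are two nodes, both with $k=1/6$, and $(\ell,m)=(1,1)$ and $(1/2,2)$. Moreover $\mu(D)=1/3$. Hence
$$\Phi(D)\geq\frac32\Bigl(\eta-\frac5{18}-\frac5{36d}\Bigr)+\frac13 .$$
This exceeds $1$ exactly when $72\eta>52+10/d$, which holds for $d\geq600$.
\end{proof}

\begin{rem}\label{small}
For $H=\Z/2$, $\Z/3$, $\Z/4$, $(\Z/2)^2$, $\Z/5$ and $\Z/6$, the sum $\sum x_vc_{n(v)}$ of Lemma \ref{weights} takes the values $32$, $42$, $47$, $48$, $148/3$ and $52$. So the last inequality fails for all the groups treated in \cite{BS} and \cite{BSS}. For $\Z/6$ it fails only by terms of order $1/d$.
\end{rem}

\section{Bounds along the exceptional divisors}\label{three}

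An exceptional divisor might have $\Phi(D)<1$. We show that this can happen only over mildly singular elliptic surfaces, where pluricanonical forms extend automatically.

The inertia generator $\gamma$ acts on $Y_D$ and preserves $j$. For a component $Z$ of $Y_D$, let $o_Z$ be the size of its orbit, and $R_Z$ the order of $\gamma^{o_Z}$ as an automorphism of $Z$. Set
$$q_Z=\deg_Z(L_1\otimes L_2^{-1}).$$
If $j$ contracts $Z$, then $q_Z\geq1$ by stability. Otherwise $q_Z\geq0$ is the number of zeros of $dj$ on $Z$. The sum of all the $q_Z$ is $10d-2$.

\begin{lem}\label{ages}
Suppose that $\age(D)<1$ and $q_Z>0$. Then $o_Z\leq2$ and $R_Z\leq4$. If $q_Z\geq5$, then $o_Z=R_Z=1$. If $R_Z=4$ and $\gamma^{o_Z}$ fixes a node on $Z$, then $\age(D)\geq3/4$.
\end{lem}

\begin{proof}
The age is additive on virtual representations. For any component $Z$, set $\mathcal Q_Z=\chi(Z,L_1)-\chi(Z,L_2)$. This is a virtual representation of dimension $q_Z$ of the cyclic group of order $R=R_Z$.

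Suppose that $R>1$, and let $\nu\leq2$ be the number of fixed points on $Z$ which are neither nodes nor marked. Choose an invariant rational section of $L_1\otimes L_2^{-1}$. Its order is $-1$ modulo $R$ at these $\nu$ points, and $0$ modulo $R$ at the other fixed points. So $\mathcal Q_Z$ is a multiple $f$ of the regular representation, minus the cotangent lines at the $\nu$ points, and $q_Z=fR-\nu$. Thus
$$\age\mathcal Q_Z=\frac{f(R-1)}2-\theta,$$
where $\theta=0$ if $\nu=0$, $\theta\leq1-1/R$ if $\nu=1$, and $\theta=1$ if $\nu=2$. If $\nu>0$ then $q_Z>0$, since $dj$ vanishes at the $\nu$ points. It follows that $\age\mathcal Q_Z\geq0$. If $q_Z>0$ and $\age\mathcal Q_Z<1$, the possible triples $(\nu,f,R)$ are
$$(0,1,2),\quad (1,1,R\leq4),\quad (1,2,2),\quad (2,1,3),\quad (2,1,4),\quad (2,2,2),\quad (2,3,2).$$

The orbit of $Z$ contributes to $\mathcal Q_D$ an induced representation, whose age is $\age\mathcal Q_Z+q_Z(o_Z-1)/2$. The nodes contribute nothing, because $L_1$ and $L_2$ have the same characters there. The only possible exception is a node whose branches are exchanged by $\gamma$. It changes the age by at most $1/2$; but then all $o_Z\geq2$, and $\age(D)\geq5d-2$. The lemma can now be read off from the list.
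\end{proof}

Let $U'\supset U$ be the set of pairs with non-constant $j$ and with no point at which $A$ and $B$ vanish to orders at least $4$ and $6$. The Weierstrass surface of such a pair has only rational double points. Let $K$ be the fraction field of the strict henselisation $\oo_K$ of $X$ at the generic point of $D$.

\begin{defi}
The divisor $D$ is \emph{mild} if the point of $M^\circ(K)$ defined by $X$ is represented by a pair $(A,B)\in U'(\oo_K)$.
\end{defi}

\begin{prop}\label{mild}
Let $d$ exceed a suitable absolute constant. If $D$ is exceptional, $\Phi(D)\leq1$ and $\age(D)<1$, then $D$ is mild.
\end{prop}

\begin{proof}
Contracting all the components except $Z$ gives a smooth model of $\pr^1$. The element $\gamma^{o_ZR_Z}$ acts trivially on its special fibre, so the model descends to the extension of $K$ of degree $o_ZR_Z$. If two components descend to the extension of degree $a$, then their distance and the values of the $\phi_c$ on them lie in $\frac1a\Z$. By Lemma \ref{ages}, we can take $a=24$ for all the components with $q_Z>0$.

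If $q_Z=0$, then $Z$ is not contracted and $dj$ vanishes nowhere on it. So each node $e$ on $Z$ maps to some $c\in\{0,1728,\infty\}$. The other component through $e$ is contracted, and $\phi_c$ has the value $\ell_em_e>0$ on it.

Hence $\ell_e\max(1,m_e)\geq1/24$ for every node. By Lemma \ref{F},
$$\sum_e\max(1,m_e)\leq24\sum_e\ell_e(1+m_e^2)\leq24/\rho .$$
In particular the number of components is bounded. For large $d$, some component $Z_0$ therefore has large $\lambda$-degree $k_0$. It carries at least $22k_0-\sum m_e$ marked points, so $q_{Z_0}\geq10k_0-2-\sum m_e\geq5$. By Lemma \ref{ages}, $Z_0$ descends to $K$.

We claim that every side attached to $Z_0$ has degree less than $1$. Otherwise its node $e$ has $k_e\geq1$, and so $F(e)>3$. The other component $Z$ through $e$ is preserved by $\gamma$, which fixes $e$. As $Z_0$ is not contracted, $q_Z>0$. Thus $R_Z\leq4$ and $\ell_e\geq1/R_Z$. If $R_Z\leq3$, then $\Phi(D)>1$. If $R_Z=4$, then $\Phi(D)>3/4+3/4$. Both contradict the hypothesis.

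On the model given by $Z_0$, the function $j$ has non-constant reduction. Hence it is the $j$-map of a pair $(A,B)$ over $\oo_K$ such that $A$, $B$ and $\Delta$ have non-zero reduction. Consider a point where a side of degree $k<1$ is attached. By (\ref{count}), either $A$ vanishes there to order $4k<4$, or $B$ vanishes to order $6k<6$. So the reduction lies in $U'$.
\end{proof}

\begin{prop}\label{extend}
A rational pluricanonical form on $X$ with poles only along exceptional divisors is regular along every mild divisor.
\end{prop}

\begin{proof}
Let $\mathcal M$ be the quotient stack of $U'$ by the image of $\C^*\times SL_2$ in $\mathrm{Aut}(U')$. It is a smooth Deligne--Mumford stack containing $M^\circ$. Let $\mathcal S$ be its normalisation in $\C(S)$. The form is regular in codimension one on $\mathcal S$, and for a mild divisor $\mathrm{Spec}\,\oo_K$ maps to an \'etale chart of $\mathcal S$. So it is enough to prove that these charts have canonical singularities. By Remark \ref{mono} and purity, $\mathcal S\to\mathcal M$ is branched only along $\mathcal N$, the locus of singular Weierstrass surfaces, and with index at most $2$.

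We first check that $U'$ is versal for the singular points of each of its surfaces. As $j$ is not constant, the Jacobian matrix of the forms $A,B$ is an injective map $\oo(1)^2\to\oo(4d)\oplus\oo(6d)$. Its cokernel $\mathcal C$ is a torsion sheaf, and $H^0(\oo(4d)\oplus\oo(6d))\to H^0(\mathcal C)$ is onto. In the Tjurina algebra of a singular point we have
$$y=3x^2+A=A'x+B'=2Ax+3B=0 .$$
Hence $(a,b)\mapsto ax+b$ maps the stalk of $\mathcal C$ onto this algebra. Each fibre contains at most one singular point, so versality follows.

We now use two theorems of Brieskorn \cite{Br}. The base of the versal deformation of a collection of rational double points is $\mathfrak h/W$, with $W$ a Weyl group, and the discriminant is the branch locus of $\mathfrak h\to\mathfrak h/W$. The fundamental group of the complement of the discriminant, modulo the squares of the meridians, is $W$. Therefore a chart of $\mathcal S$ is locally the product of a smooth germ with $\mathfrak h/W'$, for some subgroup $W'\subseteq W$.

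Let $W''\subseteq W'$ be the subgroup generated by the reflections. Then $\mathfrak h/W''$ is an affine space, on which $W'/W''$ acts linearly, by real matrices, and without quasi-reflections. The Reid--Tai criterion \cite{Re} says that such a quotient is canonical if every non-trivial element has age at least $1$. The age of a real matrix of finite order is half the codimension of its fixed space, so the criterion is satisfied.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The resultant of $A$ and $B$ is an invariant, so $\mathcal R$ is an ample $\Q$-Cartier divisor on $M$. Its pull-back $G$ to $X$ is big, and is supported on boundary divisors for which $Y_D$ is singular.

Let $D$ be exceptional and not mild. By Proposition \ref{mild}, either $\Phi(D)>1$ or $\age(D)\geq1$. In the second case $\Phi(D)\geq1$, and the inequality is strict if $Y_D$ has a node. So $\Phi(D)\geq1$, with strict inequality if $D$ lies in the support of $G$. By Lemma \ref{F}, the same holds for principal divisors.

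Let $D_{\rm m}$ be the sum of the mild exceptional divisors. Since $\Phi\geq0$ on them, (\ref{key}) gives
$$K_X+D_{\rm m}\geq\varepsilon G$$
for some $\varepsilon>0$. Thus $K_X+D_{\rm m}$ is big. By Proposition \ref{extend}, its multiples have the same sections as those of $K_X$, and so $K_X$ is big. All the lower bounds imposed on $d$ were independent of $H$ and of the component.
\end{proof}

In particular, for $d\geq d_0$ and $|H|\geq7$, no component of $S_{d,H}$ is covered by the images of countably many unirational varieties. This excludes any parametrisation by freely chosen polynomials, or by sections of vector bundles on $\pr^1$.

A very general $E$ of height $d\geq3$ has trivial Mordell--Weil group \cite{Co}, so $\Sel(E)$ is its Tate--Shafarevich group. Because Theorem \ref{main} covers all groups $H$ with a single $d_0$, it bounds the order of this group in families.

\begin{cor}\label{sha}
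Let $d\geq d_0$. Let $C$ be a smooth rational curve, not necessarily complete, with a map $C\to U$ which is non-constant in moduli and passes through a very general point $E$. Then the subgroup of the Tate--Shafarevich group of $E$ fixed by the monodromy of $C$ has order at most $6$.
\end{cor}

\begin{proof}
Otherwise it contains a finite subgroup $H$ of order at least $7$, and $C$ lifts to a rational curve in $S_{d,H}$. By Theorem \ref{main}, these rational curves lie in countably many subvarieties of dimension less than $10d-2$. There are countably many groups $H$, so a very general $E$ avoids the images of all these subvarieties.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BH} M. Bhargava and W. Ho, \emph{Coregular spaces and genus one curves}, arXiv:1306.4424.

\bibitem{BS} M. Bhargava and A. Shankar, papers on the average size of the $2$-, $3$-, $4$- and $5$-Selmer groups of elliptic curves: Ann. of Math. {\bf 181} (2015), 191--242 and 587--621; arXiv:1312.7333; arXiv:1312.7859.

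\bibitem{BSS} M. Bhargava, A. Shankar and A. Swaminathan, \emph{The second moment of the size of the $2$-Selmer group of elliptic curves}, arXiv:2110.09063.

\bibitem{BSW} M. Bhargava, A. Shankar and X. Wang, \emph{Geometry-of-numbers methods over global fields II: Coregular representations}, arXiv:2604.16978.

\bibitem{Br} E. Brieskorn, \emph{Singular elements of semi-simple algebraic groups}, Actes du Congr\`es International des Math\'ematiciens (Nice, 1970), vol.~2, 279--284; \emph{Die Fundamentalgruppe des Raumes der regul\"aren Orbits einer endlichen komplexen Spiegelungsgruppe}, Invent. Math. {\bf 12} (1971), 57--61.

\bibitem{CH} M. Cornalba and J. Harris, \emph{Divisor classes associated to families of stable varieties, with applications to the moduli space of curves}, Ann. Sci. \'Ec. Norm. Sup. (4) {\bf 21} (1988), 455--475.

\bibitem{Co} D. Cox, \emph{The Noether--Lefschetz locus of regular elliptic surfaces with section and $p_g\geq2$}, Amer. J. Math. {\bf 112} (1990), 289--329.

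\bibitem{FaM} G. Farkas and S. Mullane, \emph{On the Kodaira dimension of Hurwitz spaces}, arXiv:2101.12264.

\bibitem{FLR} T. Feng, A. Landesman and E. Rains, \emph{The geometric distribution of Selmer groups of elliptic curves over function fields}, arXiv:2003.07517.

\bibitem{FoM} M. Fortuna and G. Mezzedimi, \emph{The Kodaira dimension of some moduli spaces of elliptic K3 surfaces}, J. London Math. Soc. {\bf 104} (2021), 269--294.

\bibitem{HM} J. Harris and D. Mumford, \emph{On the Kodaira dimension of the moduli space of curves}, Invent. Math. {\bf 67} (1982), 23--88.

\bibitem{dJ} A. J. de Jong, \emph{Counting elliptic surfaces over finite fields}, Mosc. Math. J. {\bf 2} (2002), 281--311.

\bibitem{La} A. Landesman, \emph{The geometric average size of Selmer groups over function fields}, arXiv:1811.00966.

\bibitem{Mo} A. Moriwaki, \emph{Relative Bogomolov's inequality and the cone of positive divisors on the moduli space of stable curves}, J. Amer. Math. Soc. {\bf 11} (1998), 569--600.

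\bibitem{No} M. Nori, \emph{Zariski's conjecture and related problems}, Ann. Sci. \'Ec. Norm. Sup. (4) {\bf 16} (1983), 305--344.

\bibitem{OSS} C. Okonek, M. Schneider and H. Spindler, \emph{Vector bundles on complex projective spaces}, Birkh\"auser, 1980.

\bibitem{PR} B. Poonen and E. Rains, \emph{Random maximal isotropic subspaces and Selmer groups}, J. Amer. Math. Soc. {\bf 25} (2012), 245--269.

\bibitem{Re} M. Reid, \emph{Young person's guide to canonical singularities}, Proc. Sympos. Pure Math. {\bf 46}, part 1 (1987), 345--414.

\bibitem{St} Z. Stankova-Frenkel, \emph{Moduli of trigonal curves}, J. Algebraic Geom. {\bf 9} (2000), 607--662.

\end{thebibliography}
\end{document}
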